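\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\DF}[1]{{\bf #1}}
\newcommand{\ems}{\varnothing}
\newcommand{\sm}{\setminus}
\newcommand{\De}{\Delta}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}
\title{\bf Partitions of graphs under degree constraints into local block graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Call a graph a $g$-block graph if each of its cycles of length at most $g$ spans a clique. We prove that, for all $d$ and $g$, every graph of maximum degree $\De$ can be partitioned into $(1+o(1))\De/(d+1)$ induced $g$-block graphs of maximum degree at most $d$. This is asymptotically the number of parts in Lov\'asz's theorem, which controls only the degrees. It follows that, for every generalized coloring problem, line graphs of hypergraphs of large girth are extremal among graphs of maximum degree $\De$, up to $o(\De)$ colors. In particular, the number of colors needed to avoid a monochromatic copy of a $2$-connected graph $F$ is $(1+o(1))\De/(|F|-1)$ in the worst case. We also deduce that oriented graphs have dichromatic number $o(\De)$. To our knowledge, this is the first sublinear bound towards a 1979 conjecture of Erd\H{o}s and Neumann-Lara.
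\end{abstract}

\section{Introduction and main results}

In 1966, Lov\'asz \cite{Lov} showed that a graph of maximum degree $\De$ splits into $\lceil(\De+1)/(d+1)\rceil$ induced subgraphs of maximum degree at most $d$. Borodin \cite{Bor} and Bollob\'as and Manvel \cite{BM} found a Brooks-type version for degenerate parts. Borodin, Kostochka and Toft \cite{BKT} let the constraints vary from vertex to vertex, and Schweser and Stiebitz \cite{SS} carried that theorem over to hypergraphs. These results are the standard source of upper bounds for generalized colorings. Since they see only degrees, the bounds can be far from the truth. To avoid a monochromatic cycle of length $100$ they ask for about $\De/2$ colors, whereas $K_{\De+1}$ needs only about $\De/99$.

We show that, at asymptotically no cost, the parts in Lov\'asz's theorem can be made to look locally like trees of cliques. This reduces the asymptotic form of every generalized Brooks problem to one very special class of graphs.

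\subsection{Graphs, basic concepts}

All graphs are finite and simple. We write $|G|$ for the order of a graph $G$, $\De(G)$ for its maximum degree, and $N(v)$ for the set of neighbors of a vertex $v$. A \DF{block graph} is a graph in which the vertex set of every cycle is a clique. If this is required only for cycles of length at most $g$, we speak of a \DF{$g$-block graph}. We always assume $g\geq4$. Induced subgraphs of $g$-block graphs are $g$-block graphs.

A \DF{cycle of length} $\ell\geq2$ in a family $\cK$ of sets consists of distinct elements $v_1,\ldots,v_\ell$ and distinct members $K_1,\ldots,K_\ell$ of $\cK$ with $v_j,v_{j+1}\in K_j$, indices taken modulo $\ell$. By the following observation, the $g$-block graphs are the line graphs of hypergraphs of girth greater than $g$.

\begin{proposition}\label{p:block}
The maximal cliques of a $g$-block graph form a family without cycles of length at most $g$. Conversely, if the edges of $G$ are covered by a family of cliques without such cycles, then $G$ is a $g$-block graph.
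\end{proposition}

\begin{proof}
If two maximal cliques share vertices $u\neq v$, then their union contains non-adjacent vertices $x,y$, and the cycle $xuyv$ does not span a clique. If the maximal cliques form a cycle of length $3\leq\ell\leq g$, then $v_1,\ldots,v_\ell$ lie in one maximal clique. It shares two vertices with every $K_j$, and so equals all of them, which is impossible.

For the converse, let $v_1\ldots v_\ell$ be a cycle of $G$ with $\ell\leq g$, and let $K_j$ be a member containing $v_j$ and $v_{j+1}$. If $K_{j-1}\neq K_j$, then the rest of the cycle connects these two members without using $v_j$. A shortest such connection yields a cycle of length at most $g$ in the family. So all $K_j$ are equal.
\end{proof}

\subsection{Partitions and colorings of graphs}

A \DF{partition} of $G$ is a sequence of induced subgraphs, its \DF{parts}, whose vertex sets are disjoint and cover $V(G)$. Parts may be empty. A \DF{property} is a class $\cP$ of graphs that is closed under isomorphism and contains all edgeless graphs. The \DF{$\cP$-chromatic number} $\chi_\cP(G)$ is the least number of parts in a partition of $G$ into members of $\cP$. The generalized Brooks problem asks for
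$$\chi_\cP(\De)=\max\{\chi_\cP(G)\;|\;\De(G)\leq\De\}.$$
If $\cP$ is closed under induced subgraphs and every minimal graph outside $\cP$ has minimum degree at least $\delta\geq1$, then $\chi_\cP(\De)\leq\lfloor\De/\delta\rfloor+1$. The Brooks-type theorems of the subject lower this bound by at most one; see \cite{BC,BDM,BKT,Sch}.

\subsection{Problem and main result}

How much structure can be imposed on the parts in Lov\'asz's theorem without increasing their number substantially? Extending work of Kostochka, Rabern \cite{Rab} proved that non-complete $d$-regular components can be excluded. In particular, $\lceil(\De+2)/3\rceil$ parts suffice for a partition into unions of paths and triangles. Alon, Ding, Oporowski and Vertigan \cite{ADOV} and Haxell, Szab\'o and Tardos \cite{HST} studied parts with small components; see the survey \cite{Wood}. Our main result is the following. For $d\leq2$ it follows from \cite{Lov,Rab}.

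\begin{theorem}\label{t:main}
For all integers $d\geq0$ and $g\geq4$ and every $\eps>0$ there is a constant $C$ such that every graph of maximum degree at most $\De$ has a partition into at most
$$(1+\eps)\frac{\De}{d+1}+C$$
parts, each of which is a $g$-block graph of maximum degree at most $d$.
\end{theorem}

The graph $K_{\De+1}$ shows that the coefficient $1/(d+1)$ is best possible. Nor can $g$-block graphs be replaced by block graphs when $d\geq4$. To see this, take the example from \cite{ADOV}: the line graph of a $2k$-regular triangle-free graph has $\De=4k-2$, and in any partition into $k$ parts some part contains an induced cycle of length at least four.

Theorem~\ref{t:main} is proved in Section~2. In Section~3 we deduce the reduction for arbitrary properties (Theorem~\ref{t:reduction}), the results on forbidden subgraphs (Theorems~\ref{t:sub} and~\ref{t:ind}), and the bound for oriented graphs (Theorem~\ref{t:di}).

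\section{Proof of Theorem \ref{t:main}}

We first show that it suffices to construct suitable random vertex sets. Next we construct random independent sets in weighted graphs without large, almost complete bipartite subgraphs. We then reweight the given graph so that all such subgraphs are accounted for by almost disjoint near-cliques. Finally, we limit the number of vertices taken from each near-clique and avoid all other edges.

Several ingredients come from elsewhere. The moment bound in Proposition~\ref{p:cover} follows \cite{SSS}. The entropy argument in Proposition~\ref{p:pin} is the pinning technique of Montanari \cite{Mon} and Raghavendra and Tan \cite{RT}. Proposition~\ref{p:indep} is a nibble with equalizing coin flips, see \cite{MR}; for nibbles under codegree conditions, see \cite{BDMW}. The function minimized in Proposition~\ref{p:weights} is a mean-field free energy, that is, Lov\'asz's potential with an entropy term, and is related to the program of Motzkin and Straus \cite{MS}. That a lower bound on the eigenvalues forces a line graph structure is a theme going back to Hoffman \cite{Hof}.

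\subsection{Covering by random sets}

Let $\De(G)\leq\De$, where $\De$ may be any real number. A random set $S\subseteq V(G)$ is \DF{$(M,R)$-tame} if it is a function of independent random variables $\omega_u$, $u\in V(G)$, such that
\begin{itemize}
\item the event $v\in S$ depends only on the $\omega_u$ with $u$ at distance at most $R$ from $v$, and
\item $\Pr(T\subseteq S)\leq(M/\De)^{|T|}$ whenever $|T|\leq2$.
\end{itemize}

\begin{proposition}\label{p:cover}
Let $M,R,\beta>0$ be fixed, let $\De$ be sufficiently large, and let $\De(G)\leq\De$. Let $S_1,\ldots,S_k$ be $(M,R)$-tame random sets with $k\leq M\De$ and $\sum_i\Pr(v\in S_i)\geq q\geq0$ for all $v$. Then there are outcomes of $S_1,\ldots,S_k$ such that every vertex has at most $(e^{-q}+\beta)\De$ neighbors outside their union.
\end{proposition}

\begin{proof}
Sample the sets independently and put $j=\lceil\De^{1/3}\rceil$. For a set $T$ of $j$ vertices, inclusion--exclusion gives
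$$\Pr(S_i\cap T=\ems)\leq1-\sum_{v\in T}\Pr(v\in S_i)+j^2M^2/\De^2.$$
So $T$ is uncovered with probability at most $\exp(-qj+j^2M^3/\De)\leq2e^{-qj}$. Hence the number $X_v$ of uncovered neighbors of $v$ satisfies $\E\binom{X_v}{j}\leq2(e^{-q}\De)^j/j!$. By Markov's inequality, $X_v>(e^{-q}+\beta)\De$ has probability at most $2(1+\beta/2)^{-j}$. This event is mutually independent of all but at most $\De^{2R+3}$ of the corresponding events for other vertices. The Lov\'asz Local Lemma completes the proof.
\end{proof}

\subsection{Independent sets in soft graphs}

A \DF{weighted graph} $(H,w)$ is a graph $H$ with a function $w:V(H)\to(0,1]$. We write $w(X)=\sum_{v\in X}w(v)$ and call $\max_v w(N(v))$ the \DF{degree} of $(H,w)$. A \DF{portion} is a non-zero function $x$ on $V(H)$ with $0\leq x\leq w$. Its \DF{weight} is $|x|=\sum_vx(v)$. A non-empty vertex set $X$ is identified with the portion that equals $w$ on $X$ and vanishes elsewhere. For portions $x,y$ put
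$$\gap(x,y)=\frac1{|x||y|}\sum_{(u,v):\,uv\notin E(H)}x(u)y(v),$$
where pairs with $u=v$ are included. For a vertex $v$ we abbreviate $\gap(\{v\},x)$ to $\gap(v,x)$. We call $(H,w)$ \DF{$(c,\eta,\lambda)$-soft} if, for every portion $x$ with $|x|\geq c$, the set $\{v\;|\;\gap(v,x)\leq\eta\}$ has weight at most $\lambda$.

A random set $S\subseteq V(H)$ is \DF{$(M,R)$-local} if there are independent random \DF{labels} $\xi_v$, each taking finitely many values, such that the following holds. The set $Z=\{v\;|\;\xi_v\neq0\}$ of \DF{active} vertices contains $S$ and satisfies $\Pr(v\in Z)\leq Mw(v)$. Moreover, whether an active vertex $v$ lies in $S$ is determined by the set of vertices at distance at most $R$ from $v$ in $H[Z]$ and by their labels. In particular,
\begin{equation}\label{e:spread}
\Pr(T\subseteq S)\leq\prod_{v\in T}Mw(v)\quad\text{for all }T\subseteq V(H).
\end{equation}

For the rest of this subsection fix $\ga,\eta\in(0,1)$ and $\rho\geq1$, and put
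$$b=\frac\ga2\exp\Bigl(-\frac{2\rho}{\ga\eta}\Bigr),\qquad a=\frac12\Bigl(\frac b2\Bigr)^{4\rho+1}.$$
It is essential that $a$ and $b$ depend on neither $M$ nor $R$. In the next two propositions, $(H,w)$ is any $(c,\eta,1-\ga)$-soft weighted graph of degree at most $\rho$, and $S$ is any $(M,R)$-local random set with $M,R\geq1$ and $\Pr(v\in S)\leq w(v)$ for all $v$.

\begin{proposition}\label{p:pin}
For all $M$ and $C$ there is a constant $L$ such that, for every set $B$ with $w(B)\leq C$, the set
$$X=\{v\in V(H)\;|\;\Pr(S\cap N(v)\cap B=\ems)<b/2\}$$
has weight at most $Lc$.
\end{proposition}

\begin{proof}
Choose integers $m$ and $J$ with $C/m\leq b/8$ and $e^{MC}\sqrt{m/J}\leq b/8$, and put $L=2^{Jm+2}$. Suppose that $w(X)>Lc$; then $B\neq\ems$. Choose $v\in X$ and $y_1,y_2,\ldots\in B$ at random with probabilities proportional to $w$, independently of each other and of $S$. Let $Y_i$ be the indicator of $vy_i\in E(H)$. Let $h_j$ be the conditional entropy of $Y_{j+1}$ given $y_1,\ldots,y_{j+1}$ and $Y_1,\ldots,Y_j$. By exchangeability, $1\geq h_0\geq h_1\geq\cdots\geq0$. So there is an index $j\leq(J-1)m$ with $h_j-h_{j+m}\leq1/J$.

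The vertices $y_1,\ldots,y_j$ divide $X$ into at most $2^j$ classes according to adjacency. Let $X'$ be the class of $v$. Given $(y_i,Y_i)_{i\leq j}$, the vertex $v$ is distributed on $X'$ proportionally to $w$. Furthermore, $\Pr(w(X')<c)\leq2^jc/w(X)\leq1/4$. Put $W(y)=1-\gap(y,X')$ and, for $T\subseteq B$,
$$\operatorname{err}(T)=\Bigl|\Pr(N(v)\cap T=\ems\mid X')-\prod_{y\in T}(1-W(y))\Bigr|.$$

Let $1\leq\ell\leq m$, and condition on $(y_i,Y_i)_{i\leq j}$ and on $y_{j+1},\ldots,y_{j+\ell}$. The relative entropy of the law of $(Y_{j+1},\ldots,Y_{j+\ell})$ with respect to the product of its marginals has expectation
$$\ell h_j-(h_j+\cdots+h_{j+\ell-1})\leq m/J.$$
By Pinsker's inequality, the expected total variation distance between these two laws is at most $\sqrt{m/J}$. This distance bounds $\operatorname{err}(\{y_{j+1},\ldots,y_{j+\ell}\})$ whenever these $\ell$ vertices are distinct. Together with \eqref{e:spread} and $\E|S\cap B|\leq C$, we obtain
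$$\E\operatorname{err}(S\cap B)\leq\frac Cm+\sum_{\ell=1}^m\frac{(MC)^\ell}{\ell!}\sqrt{m/J}\leq\frac b4.$$

Now fix a class $X'$ with $w(X')\geq c$. The set $Y=\{y\;|\;W(y)\geq1-\eta\}$ has weight at most $1-\ga$, so $S$ misses it with probability at least $\ga$. Also $\E\sum_{y\in S}W(y)\leq\sum_yw(y)W(y)\leq\rho$. Hence, with probability at least $\ga/2$, the set $S$ misses $Y$ and $\sum_{y\in S}W(y)\leq2\rho/\ga$. Since $1-s\geq e^{-s/\eta}$ for $0\leq s\leq1-\eta$, it follows that $\E\prod_{y\in S\cap B}(1-W(y))\geq b$.

Altogether, the random vertex $v\in X$ satisfies $\Pr(S\cap N(v)\cap B=\ems)\geq3b/4-b/4=b/2$. This contradicts the definition of $X$.
\end{proof}

\begin{proposition}\label{p:avoid}
For all $M$ and $R$ there is a constant $L$ for which the following holds. There are sets $X(u)\subseteq N(u)$ with $w(X(u))\leq Lc$, one for each vertex $u$, such that for every vertex $v$ the set $U=\{u\in N(v)\;|\;v\notin X(u)\}$ satisfies $\Pr(S\cap U=\ems)\geq a$.
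\end{proposition}

\begin{proof}
For vertices $x,y$ let $\kappa(x,y)$ be the sum, over all walks from $x$ to $y$ of length between $1$ and $2R$, of the product of the weights of the inner vertices. With $\Lambda=2R\rho^{2R}$ we have $\kappa(x,y)\leq\Lambda$ and $\sum_y\kappa(x,y)w(y)\leq\Lambda$. For sets $P,P'$ write $\kappa(P,P')=\sum_{x\in P,y\in P'}w(x)w(y)\kappa(x,y)$. We first show that disjoint sets $P_1,\ldots,P_m$ satisfy
\begin{equation}\label{e:ind}
\Pr\Bigl(S\cap\bigcup_iP_i=\ems\Bigr)\geq\prod_i\Pr(S\cap P_i=\ems)-(2R+1)M^{2R+1}\sum_{i\neq j}\kappa(P_i,P_j).
\end{equation}

Let $Q_i$ be the set of last vertices of paths of length at most $R$ that start in $P_i$ and whose vertices, except possibly the last, are active. Call the restriction of $\xi$ to $Q_i$ the \DF{record} of $P_i$. Every labeling extending this record has the same record and the same set $S\cap P_i$. If $m$ records, one for each $P_i$, agree wherever they overlap, then the probability that $\xi$ extends all of them is at least the product of their probabilities.

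Take independent copies $\xi^1,\ldots,\xi^m$ of $\xi$, and consider the record of $P_i$ under $\xi^i$. Summing over tuples of records, we see that the left side of \eqref{e:ind} is at least $\prod_i\Pr(S\cap P_i=\ems)$ minus the probability that two of these records disagree. In case of a disagreement there are $i\neq j$ and a vertex of $Q_i\cap Q_j$ that is active in $\xi^i$. This gives a walk from $P_i$ to $P_j$ of length between $1$ and $2R$ that splits into a path active in $\xi^i$ and a possibly empty path active in $\xi^j$. A walk splits in at most $2R+1$ ways, so the union bound yields \eqref{e:ind}.

Choose $\theta>0$ with $2(2R+1)M^{2R+1}\rho\,\theta(\rho+\Lambda)\leq a$, and put $n=\lceil\rho/\theta^2\rceil$. For each vertex $u$ define
\begin{align*}
B_0(u)&=\{u\}\cup\{y\;|\;\kappa(u,y)\geq\theta\},\\
B_{j+1}(u)&=B_j(u)\cup\Bigl\{y\;\Big|\;\sum_{x\in B_j(u)}w(x)\kappa(x,y)\geq\theta^2\Bigr\}.
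\end{align*}
Then $w(B_n(u))\leq C:=(1+\Lambda/\theta)(1+\Lambda/\theta^2)^n$. Let $X(u)$ be the set of all $v\in N(u)$ with $\Pr(S\cap N(v)\cap B_n(u)=\ems)<b/2$. Proposition~\ref{p:pin} gives $w(X(u))\leq Lc$.

Fix $v$. We cut $U$ into pieces, one at a time. Let $U'$ be what is left of $U$, and pick $u\in U'$. If $w(B_0(u)\cap U')<\theta$, take the piece $P=\{u\}$. Then $\kappa(P,U'\sm P)\leq w(u)(\theta\rho+\theta\Lambda)$. Otherwise, since $w(U')\leq\rho$, there is an index $j<n$ with $w(U'\cap B_{j+1}(u)\sm B_j(u))\leq\theta^2$, and we take $P=B_j(u)\cap U'$. Then $w(P)\geq\theta$ and $\kappa(P,U'\sm P)\leq\theta^2\rho+\theta^2\Lambda$. In both cases
$$\kappa(P,U'\sm P)\leq w(P)\,\theta(\rho+\Lambda).$$
Moreover, $P\subseteq N(v)\cap B_n(u)$ and $v\notin X(u)$, so $\Pr(S\cap P=\ems)\geq b/2$.

As long as two pieces have weight at most $1/4$, merge them. A merged piece has weight at most $1/2$, so $S$ misses it with probability at least $1/2\geq b/2$. We end with a partition of $U$ into at most $4\rho+1$ sets $P_i$ with $\sum_{i\neq j}\kappa(P_i,P_j)\leq2\rho\,\theta(\rho+\Lambda)$. By \eqref{e:ind}, $\Pr(S\cap U=\ems)\geq2a-a=a$.
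\end{proof}

\begin{proposition}\label{p:indep}
There are $M,R\geq1$ and $c_0>0$, depending only on $\ga,\eta,\rho$, with the following property. If $(H,w)$ is $(c_0,\eta,1-\ga)$-soft, has degree at most $\rho$, and satisfies $w\leq c_0$, then it has an $(M,R)$-local random independent set $I$ with $\Pr(v\in I)\geq(1-\ga)w(v)$ for all $v$.
\end{proposition}

\begin{proof}
Put $M=1/a$, $n=\lceil3M\rho/\ga\rceil$ and $R=n+1$. Let $L$ be the constant of Proposition~\ref{p:avoid} for $(M,n)$-local sets, and put $c_0=\ga/(3M(L+1))$. We proceed in $n$ rounds. In each round every vertex is independently activated with probability at most $Mw(v)/n$. The label of a vertex is the set of rounds in which it is activated, the empty set being the label $0$.

Let $S_0=\ems$. Suppose that $S_{i-1}$ depends only on the first $i-1$ rounds, is $(M,i-1)$-local, and contains each $v$ with probability at most $(i-1)w(v)/n$. Apply Proposition~\ref{p:avoid} to $S_{i-1}$ to obtain deterministic sets $X_i(u)$. Call $v$ \DF{free} in round $i$ if $S_{i-1}$ contains no neighbor $u$ of $v$ with $v\notin X_i(u)$. This event has some probability $a_i(v)\geq a$. Activate $v$ in round $i$ with probability $w(v)/(na_i(v))$. Let $A_i$ be the set of vertices that are free and activated in round $i$, and let $S_i=S_{i-1}\cup A_i$. Then $\Pr(v\in A_i)=w(v)/n$ and $S_i$ is $(M,i)$-local, so the construction continues.

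Put $u$ into $I$ if, for some $i$, we have $u\in A_i$ and
\begin{itemize}
\item[(1)] $u$ is not activated after round $i$,
\item[(2)] no neighbor of $u$ is activated in round $i$, and
\item[(3)] for all $j>i$, no vertex of $X_j(u)$ is activated in round $j$.
\end{itemize}
The set $I$ is $(M,R)$-local. Suppose that adjacent vertices $u\in A_i$ and $v\in A_j$ with $i\leq j$ are both put into $I$. Then $i<j$ by (2). Since $v$ is free in round $j$, we get $v\in X_j(u)$, contrary to (3). So $I$ is independent.

Conditions (1)--(3) are jointly independent of the event $u\in A_i$. One of them fails with probability at most $Mc_0+M\rho/n+MLc_0\leq\ga$. By (1), the events for different $i$ are disjoint. Summing over $i$ gives $\Pr(u\in I)\geq(1-\ga)w(u)$.
\end{proof}

\subsection{Positive weightings}

A weighted graph $(G,w)$ is \DF{$\delta$-positive} if every function $f:V(G)\to\mathbb{R}$ satisfies
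$$\sum_{(u,v):\,uv\in E(G)}w(u)w(v)f(u)f(v)\geq-\delta\sum_vw(v)f(v)^2.$$
We show that every graph can be covered almost evenly by such weighted graphs, with almost no loss in the degree.

\begin{proposition}\label{p:weights}
For all $\rho,\delta>0$ and $\ga\in(0,1)$ there is a constant $A$ such that the following holds whenever $k,\De\geq A$ and $\De(G)\leq\De$. There are induced subgraphs $G_1,\ldots,G_k$ of $G$ and weights $w_i\leq A/\De$ such that each $(G_i,w_i)$ is $\delta$-positive and has degree at most $\rho+\ga$, and
$$\sum_{i:\,v\in V(G_i)}w_i(v)\geq(1-\ga)k\rho/\De\quad\text{for all }v\in V(G).$$
\end{proposition}

\begin{proof}
Put $\tau=\min\{\delta/2,\ga/\ln(1/\ga)\}$, $A_0=e^{\rho/\tau}$ and $A=\max\{1,\rho A_0,2\rho A_0^2/\tau\}$. Among all non-negative functions $x_1,\ldots,x_k$ on $V(G)$ with $\sum_ix_i(v)=k$ for all $v$, choose those that minimize
$$\Phi=\sum_{i=1}^k\Bigl(\frac\rho\De\sum_{uv\in E(G)}x_i(u)x_i(v)+\tau\sum_vx_i(v)\ln x_i(v)\Bigr).$$
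All values $x_i(v)$ are positive, because $s\ln s$ has derivative $-\infty$ at $0$. Put $w_i=\rho x_i/\De$. At the minimum, $w_i(N(v))+\tau\ln x_i(v)$ does not depend on $i$. Averaging over $i$ and using the concavity of the logarithm, we get
$$w_i(N(v))+\tau\ln x_i(v)\leq\rho.$$
Thus $x_i\leq A_0$. Let $G_i$ be induced by the vertices with $x_i(v)\geq\ga$. All assertions except positivity follow.

Fix $i$ and a function $f$ on $V(G_i)$, extended by zero, and put $y=x_if$. Perturb each $x_j$ in the direction $y\cdot(\mathbf 1_{j=i}-x_j/k)$. These directions sum to zero, so the second derivative of $\Phi$ along the perturbation is non-negative. It equals
$$\frac\rho\De\sum_{(u,v):\,uv\in E(G)}y(u)y(v)(1+\sigma_{uv})+\tau\sum_vy(v)^2\Bigl(\frac1{x_i(v)}-\frac1k\Bigr),$$
where $\sigma_{uv}=\sum_jx_j(u)x_j(v)/k^2-(x_i(u)+x_i(v))/k$. We have $|\sigma_{uv}|\leq2A_0/k$ and
$$\sum_{(u,v):\,uv\in E(G)}|y(u)y(v)|\leq\De\sum_vy(v)^2\leq\De A_0\sum_vx_i(v)f(v)^2.$$
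Therefore
$$\frac\rho\De\sum_{(u,v):\,uv\in E(G)}y(u)y(v)\geq-\Bigl(\tau+\frac{2\rho A_0^2}k\Bigr)\sum_vx_i(v)f(v)^2\geq-\delta\sum_vx_i(v)f(v)^2.$$
Multiplying by $\rho/\De$ completes the proof.
\end{proof}

Positive graphs become soft after the removal of almost disjoint near-cliques.

\begin{proposition}\label{p:hubs}
For all $\rho\geq1$ and $\ga\in(0,1/2)$ there are an integer $t$ and $\eta\in(0,\ga)$ such that for every $c>0$ there is a $\delta>0$ with the following property. Every $\delta$-positive weighted graph $(G,w)$ of degree at most $\rho$ has a family of vertex sets, called \DF{hubs}, such that:
\begin{itemize}
\item[\upshape(a)] Each vertex $v$ lies in at most $t$ hubs, and $\gap(v,K)\leq\ga$ for each hub $K\ni v$.
\item[\upshape(b)] Any two distinct hubs intersect in a set of weight at most $c$.
\item[\upshape(c)] If $G_0$ is obtained from $G$ by deleting all edges whose ends lie in a common hub, then $(G_0,w)$ is $(c,\eta,\ga)$-soft.
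\end{itemize}
\end{proposition}

\begin{proof}
Put $t=\lceil4\rho/\ga\rceil$. Choose $\eta>0$ such that $\theta=500\rho t^2\eta$ satisfies $t\,5^{t+2}\theta\leq\ga/2$. Given $c$, put $c_1=\min\{c,\ga\}/(4t^2)$ and $\delta=\eta c_1/8$.

Let $x,y,z$ be portions of weight at least $c_1$, and let $f=(x/|x|-2y/|y|+z/|z|)/w$. Then $\sum_vw(v)f(v)^2\leq16/c_1$. As the coefficients $1,-2,1$ sum to zero, positivity gives
$$\gap(x,x)+4\gap(y,y)+\gap(z,z)+2\gap(x,z)\leq4\gap(x,y)+4\gap(y,z)+2\eta.$$
Writing $D(x,y)=\max\{\gap(x,y),\eta\}$, we obtain
\begin{equation}\label{e:tri}
D(x,z)\leq5\max\{D(x,y),D(y,z)\}.
\end{equation}

A \DF{core} is a set $C$ with $w(C)\geq\ga$ and $\gap(C,C)\leq5\eta$. By the degree bound, a core has weight at most $2\rho$. Let $\cC$ be a maximal family of cores whose pairwise intersections have weight at most $1/t^2$. For $C\in\cC$ let $B(C)=\{v\;|\;\gap(v,C)\leq\theta\}$. By Markov's inequality, a portion $x$ with $\gap(x,C)\leq\theta/2$ has at least half of its weight on $B(C)$. In particular, $w(B(C))\geq\ga/2$. For distinct $C_1,\ldots,C_t\in\cC$ and any vertex $v$ we have
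\begin{equation}\label{e:few}
\sum_{j=1}^t(1-\gap(v,C_j))<t/2,
\end{equation}
since otherwise $w(N(v))\geq\ga t/2-\binom t2/t^2>\rho$. So each vertex lies in fewer than $t$ of the sets $B(C)$.

Form an auxiliary graph on $\cC$ by joining $C$ and $C'$ if $w(B(C)\cap B(C'))\geq c_1$. By \eqref{e:tri}, joined cores satisfy $D(C,C')\leq5\theta$, and any two members of a connected set of at most $t$ cores satisfy $D(C,C')\leq5^t\theta\leq1/2$. If there were a connected set of $t$ cores, then averaging over the vertices of one of them would contradict \eqref{e:few}. Thus every component has fewer than $t$ members.

For a component, let $K^*$ be the union of its sets $B(C)$. Let $C,C'$ belong to this component, and let $X\subseteq B(C)$ have weight at least $c_1$. Two applications of \eqref{e:tri} give $D(X,B(C'))\leq5^{t+2}\theta$. Hence $\gap(X,K^*)\leq t\,5^{t+2}\theta\leq\ga/2$. It follows that the vertices $v\in K^*$ with $\gap(v,K^*)>\ga/2$ have total weight at most $tc_1\leq\min\{c,\ga\}/4$. Delete them from $K^*$, and let the remaining set $K$ be the hub of the component. Since $w(K)\geq w(K^*)/2$, statement (a) holds. Two hubs intersect in weight at most $t^2c_1$, which proves (b).

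To prove (c), let $|x|\geq c$, and let $Y$ be the set of vertices whose gap to $x$ in $G_0$ is at most $\eta$. Suppose that $w(Y)>\ga$. In $G$ we have $D(x,Y)=\eta$, so $Y$ is a core by \eqref{e:tri}. By the maximality of $\cC$, there is a $C\in\cC$ such that $O=Y\cap C$ has weight at least $1/t^2$. Both $\gap(Y,O)$ and $\gap(O,C)$ are at most $5\eta\cdot2\rho t^2$. Now \eqref{e:tri} yields $D(Y,C)\leq50\rho t^2\eta$ and $D(x,C)\leq\theta/2$. So both $x$ and $Y$ have at least half of their weight on $B(C)$, and at least a quarter on the hub of the component of $C$. Their gap in $G_0$ is therefore at least $1/16>\eta$, a contradiction.
\end{proof}

\subsection{Construction of the partition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $r=d+1$. Call a vertex set \DF{good} if it induces a $g$-block graph of maximum degree at most $d$. Subsets of good sets are good. We choose constants in the following order.
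\begin{itemize}
\item Choose $0<\ga\leq1/(20r)$ with $(1+\ga)/(1-13\ga r)\leq1+\eps$, and put $\lambda=1-6\ga r$.
\item Take $t,\eta$ from Proposition~\ref{p:hubs} for $\rho=r$ and $\ga$. Put $\theta=\eta/(2t)$ and $\eta'=\theta\eta/2$.
\item Take $M,R,c_0$ from Proposition~\ref{p:indep} for $\ga$, $\eta'$ and $\rho=2r$.
\item Choose $c>0$ with $tc\leq\eta\theta c_0/2$, $t^2c\leq\ga$ and $g(tMr)^gc\leq\ga$. Take $\delta$ from Proposition~\ref{p:hubs}.
\item Take $A$ from Proposition~\ref{p:weights} for $\rho=(1-9\ga r)r$, $\delta$ and $\ga$.
\end{itemize}
Let $\De$ be sufficiently large, let $\De(G)\leq\De$, and put $k=\lceil\ga\De/r\rceil$. Consider one of the $k$ weighted graphs given by Proposition~\ref{p:weights}, and denote it by $(G',w)$. It has degree at most $(1-8\ga r)r$, and $w\leq A/\De\leq c_0$. Take its hubs and the graph $G_0$ from Proposition~\ref{p:hubs}. By (a) and (b), every vertex $v$ satisfies
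$$(1-\ga)\sum_{K\ni v}w(K)\leq w(N_{G'}(v))+t^2c\leq(1-7\ga r)r.$$
Hence
\begin{equation}\label{e:sum}
\sum_{K\ni v}w(K)\leq\lambda r.
\end{equation}

Give each hub $K$ a set of $s_K=\lceil w(K)/\lambda\rceil$ \DF{slots}. A \DF{node over} $v\in V(G')$ consists of $v$ and a choice of one slot in each hub containing $v$. Divide $w(v)$ equally among the nodes over $v$, and denote the node weights by $w$ as well. The nodes that choose a given slot of $K$ have total weight $w(K)/s_K\leq\lambda$.

Define a graph $H$ on the nodes. Two distinct nodes over $u$ and $v$ are adjacent if
\begin{itemize}
\item[(i)] $uv\in E(G_0)$, or
\item[(ii)] $u$ and $v$ lie in a common hub $K$, and the two nodes choose the same slot of $K$ or $uv\notin E(G')$.
\end{itemize}
In particular, nodes over the same vertex are adjacent. By \eqref{e:sum}, $(H,w)$ has degree at most $2r$.

\begin{claim}\label{c:soft}
$(H,w)$ is $(c_0,\eta',1-\ga)$-soft.
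\end{claim}

Let $x$ be a portion of $H$ with $|x|\geq c_0$, and let $Y$ be the set of nodes $y$ with $\gap(y,x)\leq\eta'$. For a hub $K$, let $x_K$ be the restriction of $x$ to the nodes over $K$. Summing over the nodes of each vertex projects a portion of $H$ to a portion of $G_0$ of the same weight.

\medskip\noindent{\bf Case A:} {\it $|x_K|\leq\theta|x|$ for every hub $K$.} Let $y\in Y$ be a node over $v$. The hubs containing $v$ carry at most $t\theta|x|=\eta|x|/2$ of the weight of $x$. So in $G_0$ the gap from $v$ to the projection of $x$ is at most $\eta'+\eta/2\leq\eta$. By Proposition~\ref{p:hubs}(c), $w(Y)\leq\ga$.

\medskip\noindent{\bf Case B:} {\it $|x_K|>\theta|x|$ for some hub $K$.} Every $y\in Y$ satisfies $\gap(y,x_K)\leq\eta'/\theta=\eta/2$. If $y$ lies over $v\notin K$, then the hubs containing $v$ carry at most $tc\leq\eta|x_K|/2$ of the weight of $x_K$. So in $G_0$ the gap from $v$ to the projection of $x_K$ is at most $\eta$. Since $|x_K|\geq c$, these nodes $y$ have total weight at most $\ga$.

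Let $Y_K$ consist of the other nodes of $Y$. For a node over $K$, its neighbors over $K$ have total weight at most $\lambda+\ga w(K)+tc$. The three terms account for the same slot of $K$, for non-edges of $G'$, and for other hubs. Counting the weighted edges between $x_K$ and $Y_K$ in two ways gives
$$(1-\ga)w(Y_K)\leq\lambda+\ga r+\ga\leq1-4\ga.$$
Thus $w(Y)\leq\ga+(1-3\ga)\leq1-\ga$, and the claim is proved.

\begin{claim}\label{c:good}
There is an $(MA,2R+2g)$-tame random subset $S$ of $V(G)$ that is always good and satisfies $\Pr(v\in S)\geq(1-2\ga)w(v)$ for all $v\in V(G')$.
\end{claim}

By Claim~\ref{c:soft}, Proposition~\ref{p:indep} gives an $(M,R)$-local random independent set $I$ of $H$. Call a vertex active if a node over it is active. Vertices are active independently, each with probability at most $Mw(v)$. Let $S$ consist of those vertices that have a node in $I$ and do not lie on a cycle of length at most $g$, in the family of hubs, all of whose vertices are active.

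Fix a node $z$ over $v=v_1$. To specify such a cycle of length $\ell$, choose $K_1$ and $K_\ell$, then $v_2,K_2,\ldots,v_{\ell-1},K_{\ell-1}$, and finally $v_\ell\in K_{\ell-1}\cap K_\ell$. The last set has weight at most $c$, and every hub has weight at most $r$. So the probability that $z$ is active and $v$ lies on such a cycle is at most
$$Mw(z)\sum_{\ell=2}^gt^\ell(Mr)^{\ell-2}Mc\leq\ga w(z).$$
As $I$ has at most one node over $v$, it follows that $\Pr(v\in S)\geq(1-2\ga)w(v)$.

By (i), every edge of $G[S]$ lies in a hub. By (ii), $S\cap K$ is a clique with at most $s_K$ vertices for every hub $K$. Since $s_K-1<w(K)/\lambda$, inequality \eqref{e:sum} shows that all degrees in $G[S]$ are less than $r$. By Proposition~\ref{p:block}, $S$ is good.

Finally, let $\omega_v$ be the tuple of labels of the nodes over $v$. By Proposition~\ref{p:hubs}(a), any two vertices of a hub have a common neighbor. So the event $v\in S$ depends only on variables within distance $2R+2g$ of $v$ in $G$. Also $\Pr(T\subseteq S)\leq(MA/\De)^{|T|}$ for all $T$. This proves the claim.

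\medskip
Applying Claim~\ref{c:good} to all $k$ weighted graphs, we obtain tame good sets $S_1,\ldots,S_k$ such that every vertex $v$ of $G$ satisfies
$$\sum_i\Pr(v\in S_i)\geq(1-2\ga)(1-\ga)(1-9\ga r)\ga\geq(1-12\ga r)\ga.$$
Apply Proposition~\ref{p:cover} with $\beta=\ga^2/2$, and use $e^{-q}\leq1-q+q^2/2$. We find $k$ good sets whose removal leaves a graph of maximum degree at most $\De-(1-13\ga r)\ga\De$. For large $\De$ we have $k\leq(1+\ga)\ga\De/r$, which is at most $(1+\eps)/r$ times the decrease of the degree bound.

Repeat this step until the degree bound drops below a constant $\De_0=\De_0(d,g,\eps)$. Then color the rest properly with at most $\De_0+1$ colors. Passing to subsets makes all these good sets disjoint, and the theorem holds with $C=\De_0+1$.
\end{proof}

\section{Applications of Theorem \ref{t:main}}

\subsection{The generalized Brooks problem}

Let $\chi_{\cP,g}(\De)$ be the maximum of $\chi_\cP(G)$ over all $g$-block graphs $G$ with $\De(G)\leq\De$. For every property, and every fixed $g$, these graphs are asymptotically the worst ones.

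\begin{theorem}\label{t:reduction}
For every property $\cP$ and every $g\geq4$,
$$\lim_{\De\to\infty}\frac{\chi_\cP(\De)}\De=\lim_{\De\to\infty}\frac{\chi_{\cP,g}(\De)}\De=\inf_{d\geq0}\frac{\chi_{\cP,g}(d)}{d+1}.$$
\end{theorem}

\begin{proof}
Let $\alpha$ be the infimum. Coloring each part of the partition in Theorem~\ref{t:main} with its own colors gives $\limsup\chi_\cP(\De)/\De\leq\chi_{\cP,g}(d)/(d+1)$ for every $d$. On the other hand, $\chi_\cP(\De)\geq\chi_{\cP,g}(\De)\geq\alpha(\De+1)$.
\end{proof}

\subsection{Forbidden subgraphs}

Suppose that no part may contain a given connected graph $F$ with at least two vertices. The degree-based theorems give about $\De/\De(F)$ colors, by Lov\'asz's theorem with $d=\De(F)-1$. The complete graph needs about $\De/(|F|-1)$ colors. For $2$-connected $F$ the lower bound is the right one.

\begin{theorem}\label{t:sub}
Let $\cF$ be a non-empty finite family of $2$-connected graphs, let $h$ be the least order of a member, and let $\cP$ be the class of graphs with no subgraph in $\cF$. Then
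$$\chi_\cP(\De)=(1+o(1))\frac\De{h-1}.$$
\end{theorem}

\begin{proof}
The graph $K_{\De+1}$ gives the lower bound. For the upper bound, apply Theorem~\ref{t:main} with $d=h-2$ and with $g$ at least the largest order of a member of $\cF$. Any two vertices of a $2$-connected graph lie on a common cycle. So a copy of a member of $\cF$ in a part would span a clique of order at least $d+2$, which is impossible.
\end{proof}

For forbidden induced subgraphs, studied by Brown and Corneil \cite{BC}, we can say exactly when linearly many colors are needed.

\begin{theorem}\label{t:ind}
Let $\cF$ be a finite family of connected graphs of order at least two, and let $\cP$ be the class of graphs with no induced subgraph in $\cF$. Then $\chi_\cP(\De)=o(\De)$ if and only if no member of $\cF$ is a block graph.
\end{theorem}

\begin{proof}
If no member is a block graph and $g$ is at least the order of every member, then all $g$-block graphs belong to $\cP$. So the limit in Theorem~\ref{t:reduction} is zero.

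Now let $F\in\cF$ be a block graph of order $h$. For every $D\geq2$ there is an $h$-uniform $D$-regular hypergraph of girth greater than $2h$, since there are biregular bipartite graphs with any prescribed degrees and arbitrarily large girth \cite{FLSUW}. Say it has $n$ points. Its line graph has $nD/h$ vertices and maximum degree $h(D-1)$. In a coloring with fewer than $D/h^2$ colors, some class consists of more than $hn$ hyperedges. Repeatedly delete from this class all hyperedges through a point that lies in at most $h$ of them. A non-empty family remains in which every covered point has degree greater than $h$.

Map one vertex of $F$ to a hyperedge of this family. Whenever a vertex is mapped to a hyperedge $e$, assign its untreated blocks to distinct points of $e$, different from the point through which $e$ was reached. Map the other vertices of each such block to distinct further hyperedges through its point. By the girth condition, this produces a monochromatic induced copy of $F$. Hence $\chi_\cP(\De)\geq\De/h^3$.
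\end{proof}

\subsection{Different degree constraints}

The theorem of Borodin and of Bollob\'as and Manvel assumes $k_1+\cdots+k_p\geq\De$. A slightly stronger assumption gives much more structure.

\begin{corollary}
For all $m\geq1$, $g\geq4$ and $\eps>0$ there is a constant $C$ with the following property. If $k_1,\ldots,k_p\in\{1,\ldots,m\}$ and $k_1+\cdots+k_p\geq(1+\eps)\De(G)+C$, then $G$ has a partition $(G_1,\ldots,G_p)$ into $g$-block graphs with $\De(G_i)<k_i$ for all $i$.
\end{corollary}

\begin{proof}
Let $C_0\geq1$ be a constant for which Theorem~\ref{t:main} holds for all $d<m$, and put $C=m^2C_0$. Let $p_j$ be the number of indices $i$ with $k_i=j$. For each $j$ with $p_j\geq C_0$ put $\De_j=\lfloor j(p_j-C_0)/(1+\eps)\rfloor$. Then $\sum_j(\De_j+1)>\De(G)$. By the general form of Lov\'asz's theorem \cite{Lov}, $G$ has a partition into parts of maximum degrees at most $\De_j$. Apply Theorem~\ref{t:main} with $d=j-1$ to the part with index $j$.
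\end{proof}

\subsection{The dichromatic number of oriented graphs}

The \DF{dichromatic number} $\vec\chi(\vec G)$ of a digraph $\vec G$ is the least number of parts in a partition into acyclic induced subdigraphs. An \DF{oriented graph} is an orientation of a simple graph. Erd\H{o}s and Neumann-Lara \cite{Erd} conjectured that oriented graphs of maximum degree $\De$ have dichromatic number $O(\De/\log\De)$.

The upper bounds known to us are all linear. They are usually stated in terms of $\tilde\De=\max_v\sqrt{d^+(v)d^-(v)}$. Harutyunyan and Mohar \cite{HM} proved the bound $(1-e^{-13})\tilde\De$ for large $\tilde\De$. Golowich \cite{Gol} lowered the coefficient to $\sqrt{2/3}$, and Kawarabayashi and Picasarri-Arrieta \cite{KP} lowered it to $\sqrt2/2$. The bound $O_r(\De/\log\De)$ recently announced for the chromatic number of $K_r$-free graphs \cite{OAI} does not cover oriented graphs, as these may contain large tournaments.

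\begin{theorem}\label{t:di}
For every $\eps>0$ there is a constant $C$ such that every oriented graph $\vec G$ satisfies $\vec\chi(\vec G)\leq\eps\tilde\De(\vec G)+C$.
\end{theorem}

We use the following result from \cite{BKNP}.

\begin{theorem}[Bonamy, Kelly, Nelson and Postle]\label{t:bknp}
If $\De$ is sufficiently large and $\omega\geq2$, then every graph of maximum degree at most $\De$ and clique number at most $\omega$ has chromatic number at most $72\De\sqrt{\ln\omega/\ln\De}$.
\end{theorem}

We also need a consequence of the regularity lemma. Given $s\geq2$, put $J=s^22^{\binom s2}$. Let $U$ be a union of disjoint vertex sets $V_1,\ldots,V_J$ of equal size in a tournament. An $s$-subset of $U$ is \DF{bad} if it contains no arc from $V_i$ to $V_j$ with $i<j$. We call $U$, together with this partition, a \DF{ladder} if it has at most $2^{1-\binom s2}|U|^s$ bad subsets.

\begin{proposition}\label{p:ladder}
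For every $s\geq2$ there are $\beta>0$ and $n_0$ such that every tournament on $n\geq n_0$ vertices contains a ladder with at least $\beta n$ vertices.
\end{proposition}

\begin{proof}
Let $\sigma>0$ be small in terms of $s$. By the regularity lemma for digraphs \cite{AS} and Tur\'an's theorem, there are $2^J$ disjoint sets of equal size at least $\beta n$ that are pairwise $\sigma$-regular. Orient each pair of these sets in the direction of the majority of its arcs. Every tournament on $2^J$ vertices contains a transitive tournament on $J$ vertices. So we find sets $V_1,\ldots,V_J$ such that, for $i<j$, the arcs from $V_j$ to $V_i$ form a $\sigma$-regular pair of density at most $1/2$.

Among all $s$-tuples from $U$, a fraction of at most $\binom s2/J\leq\frac12 2^{-\binom s2}$ has two entries in the same set $V_i$. By the counting lemma, a fraction of at most $\frac32 2^{-\binom s2}$ of the other tuples forms a bad set.
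\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:di}]
Let $0<\eps<1$. The main step is to show that, for all large $d$, every orientation of a $4$-block graph $G$ with $\De(G)\leq d$ has dichromatic number at most $5\eps d$.

Choose a large integer $m$, and put $s=2\lceil\log_2(4m)\rceil+3$ and $\theta=1/(16m^2)$. By Theorem~\ref{t:bknp}, we may assume that graphs of maximum degree at most $48m$ and clique number at most $s+1$ have chromatic number at most $\eps^2m$. Take $J,\beta,n_0$ as above, and let $d$ be large.

In what follows, $K$ denotes a maximal clique of $G$. By Proposition~\ref{p:block}, two of these share at most one vertex, so $\sum_{K\ni v}|K|\leq2d$ for every $v$. From each $K$ remove ladders by Proposition~\ref{p:ladder}, as long as more than $\theta d$ vertices remain. Let $K^0$ be the set of remaining vertices. Call $K$ \DF{large} if $K\neq K^0$. Each vertex lies in at most $2/\theta$ large cliques.

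Make the following independent random choices. Every large clique $K$ selects one of its ladders $U$, with probability
$$p_U=|U|/|K\sm K^0|\geq|U|/|K|\geq\beta\theta/2,$$
and a uniform offset $o_K\in\{1,\ldots,2J\}$. Every vertex $v$ selects a uniform position $\pi(v)\in\{J+1,\ldots,2J\}$. A vertex $v\in K\sm K^0$ \DF{fits} $K$ if it lies in the set $V_j$ of the selected ladder, for some $j$, and $\pi(v)=o_K+j$. For every value of $\pi(v)$, this has probability $p_U/(2J)$, where $U$ is the ladder of $K$ containing $v$. So the probability $q_v$ that $v$ fits all $K$ with $v\in K\sm K^0$ is at least $q_0=(\beta\theta/(4J))^{2/\theta}$.

Activate each vertex $v$ independently with probability $m/(dq_v)$. Let $Z$ be the set of activated vertices that fit all these cliques. Then $\Pr(v\in Z)=m/d$.

Fix $v$. Condition on the choices of $v$ and of the large cliques containing $v$, and suppose that they put $v$ into $Z$. Let $K\ni v$. Since maximal cliques share at most one vertex, the events $u\in Z$ for $u\in K\sm\{v\}$ are conditionally independent. Such an event has probability $m/d$ if $u\in K^0$. If $u$ lies in the selected ladder $U$ of $K$, its probability is at most
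$$\frac1J\cdot\frac{2Jq_u}{p_U}\cdot\frac m{dq_u}\leq\frac{2m|K|}{d|U|}.$$
For all other $u$ it is zero. Consider the following three events.
\begin{itemize}
\item[(1)] The vertex $v$ has more than $48m$ neighbors in $Z$. The expected number of such neighbors is at most $\sum_{K\ni v}3m|K|/d\leq6m$.
\item[(2)] For some $K\ni v$, two vertices of $K^0\sm\{v\}$ lie in $Z$. The expected number of such pairs is at most $\sum_{K\ni v}\theta d|K|(m/d)^2\leq2\theta m^2=1/8$.
\item[(3)] For some large $K\ni v$, a bad subset of its selected ladder lies in $Z\sm\{v\}$. The expected number of such subsets is at most
$$2^{1-\binom s2}\sum_{K\ni v}(2m|K|/d)^s\leq2^{1-\binom s2}(4m)^s\leq1/8.$$
\end{itemize}
Each of them has conditional probability at most $1/8$. Let $S$ be the set of all $v\in Z$ for which none of them occurs. Then $\Pr(v\in S)\geq m/(2d)$. Attaching the choices of each large clique to one of its vertices, we see that $S$ is $(m/q_0,2)$-tame with respect to the degree bound $d$.

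Let $B$ be the graph on $S$ whose edges correspond to the arcs $x\to y$ with $\pi(x)\geq\pi(y)$. Independent sets of $B$ are acyclic, and $\De(B)\leq48m$. A clique of $B$ containing $v$ lies in some $K\ni v$. Apart from $v$, it has at most one vertex in $K^0$. It also has at most $s-1$ further vertices in the selected ladder, because there $\pi=o_K+j$ on $V_j$, so that $s$ such vertices would form a bad set. Thus $B$ has clique number at most $s+1$, and $S$ splits into at most $\eps^2m$ acyclic sets.

Apply Proposition~\ref{p:cover} to $k=\lceil2d/(\eps m)\rceil$ copies of $S$. The uncovered vertices induce a graph of maximum degree at most $(e^{-1/\eps}+\eps)d\leq2\eps d$, which we color properly. In total we use at most $k\eps^2m+2\eps d+1\leq5\eps d$ acyclic sets. This completes the main step.

Fix such a $d$. By Theorem~\ref{t:main}, a graph of maximum degree at most $\De$ has a partition into $2\De/d+O(1)$ parts that are $4$-block graphs of maximum degree at most $d$. So each of its orientations has dichromatic number at most $10\eps\De+O_\eps(1)$.

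Finally, let $\vec G$ be any oriented graph, and let $\alpha>0$. The vertices with $\min\{d^+(v),d^-(v)\}\leq\alpha\tilde\De$ can be split greedily into at most $\alpha\tilde\De+1$ acyclic sets. Every other vertex has total degree at most $2\tilde\De/\alpha$. The bound just proved, with $\eps=\alpha^2$, gives $\vec\chi(\vec G)\leq21\alpha\tilde\De+O_\alpha(1)$. Since $\alpha\in(0,1)$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\section{Concluding remarks}

The exact bound of Lov\'asz does not hold for $g$-block graphs. Let $d\geq2$ be even, let $k$ be odd, and put $\De=(d+1)k-1$. In $K_{\De+2}$ minus a perfect matching, every induced $4$-block graph of maximum degree at most $d$ has at most $d+1$ vertices. So $k$ parts do not suffice. We do not know whether Theorem~\ref{t:main} holds with $\eps=0$. It would also be interesting to have versions for list assignments, for the variable constraints of \cite{BKT,SS}, and for graphs with parallel edges.

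Theorem~\ref{t:reduction} tells us where to look for extremal graphs, but it does not give a closed formula for the limit. Such a formula for a single forbidden subgraph with a cut vertex would be a natural next step. Finally, the bound in Theorem~\ref{t:di} decays very slowly, and our method does not reach the order $\De/\log\De$ conjectured by Erd\H{o}s and Neumann-Lara.

\begin{thebibliography}{99}\small
\bibitem{ADOV} N.~Alon, G.~Ding, B.~Oporowski and D.~Vertigan, Partitioning into graphs with only small components, \emph{J. Combin. Theory Ser. B} 87 (2003), 231--243.
\bibitem{AS} N.~Alon and A.~Shapira, Testing subgraphs in directed graphs, \emph{J. Comput. System Sci.} 69 (2004), 354--382.
\bibitem{BM} B.~Bollob\'as and B.~Manvel, Optimal vertex partitions, \emph{Bull. London Math. Soc.} 11 (1979), 113--116.
\bibitem{BKNP} M.~Bonamy, T.~Kelly, P.~Nelson and L.~Postle, Bounding $\chi$ by a fraction of $\Delta$ for graphs without large cliques, \emph{J. Combin. Theory Ser. B} 157 (2022), 263--282.
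\bibitem{Bor} O.~V.~Borodin, On decomposition of graphs into degenerate subgraphs, \emph{Metody Diskret. Analiz.} 28 (1976), 3--11.
\bibitem{BKT} O.~V.~Borodin, A.~V.~Kostochka and B.~Toft, Variable degeneracy: extensions of Brooks' and Gallai's theorems, \emph{Discrete Math.} 214 (2000), 101--112.
\bibitem{BDM} M.~Borowiecki, E.~Drgas-Burchardt and P.~Mih\'ok, Generalized list colourings of graphs, \emph{Discuss. Math. Graph Theory} 15 (1995), 185--193.
\bibitem{BDMW} P.~Bradshaw, A.~Dhawan, A.~Methuku and M.~C.~Wigal, Toward Vu's conjecture, arXiv:2508.16818.
\bibitem{BC} J.~I.~Brown and D.~G.~Corneil, On generalized graph colorings, \emph{J. Graph Theory} 11 (1987), 87--99.
\bibitem{Erd} P.~Erd\H{o}s, Problems and results in number theory and graph theory, in: \emph{Proc. Ninth Manitoba Conference on Numerical Mathematics and Computing} (1979), 3--21.
\bibitem{FLSUW} Z.~F\"uredi, F.~Lazebnik, \'A.~Seress, V.~A.~Ustimenko and A.~J.~Woldar, Graphs of prescribed girth and bi-degree, \emph{J. Combin. Theory Ser. B} 64 (1995), 228--239.
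\bibitem{Gol} N.~Golowich, The $m$-degenerate chromatic number of a digraph, \emph{Discrete Math.} 339 (2016), 1734--1743.
\bibitem{HM} A.~Harutyunyan and B.~Mohar, Strengthened Brooks' theorem for digraphs of girth at least three, \emph{Electron. J. Combin.} 18 (2011), P195.
\bibitem{HST} P.~Haxell, T.~Szab\'o and G.~Tardos, Bounded size components---partitions and transversals, \emph{J. Combin. Theory Ser. B} 88 (2003), 281--297.
\bibitem{Hof} A.~J.~Hoffman, On graphs whose least eigenvalue exceeds $-1-\sqrt2$, \emph{Linear Algebra Appl.} 16 (1977), 153--165.
\bibitem{KP} K.~Kawarabayashi and L.~Picasarri-Arrieta, An analogue of Reed's conjecture for digraphs, in: \emph{Proc. SODA 2025}.
\bibitem{Lov} L.~Lov\'asz, On decomposition of graphs, \emph{Studia Sci. Math. Hungar.} 1 (1966), 237--238.
\bibitem{MR} M.~Molloy and B.~Reed, \emph{Graph Colouring and the Probabilistic Method}, Springer, 2002.
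\bibitem{Mon} A.~Montanari, Estimating random variables from random sparse observations, \emph{European Trans. Telecommun.} 19 (2008), 385--403.
\bibitem{MS} T.~S.~Motzkin and E.~G.~Straus, Maxima for graphs and a new proof of a theorem of Tur\'an, \emph{Canad. J. Math.} 17 (1965), 533--540.
\bibitem{OAI} OpenAI, Correspondence coloring graphs with a forbidden clique, preprint (2026), github.com/openai/math.
\bibitem{Rab} L.~Rabern, Destroying non-complete regular components in graph partitions, arXiv:1102.1169.
\bibitem{RT} P.~Raghavendra and N.~Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, in: \emph{Proc. SODA 2012}, 373--387.
\bibitem{SSS} J.~P.~Schmidt, A.~Siegel and A.~Srinivasan, Chernoff--Hoeffding bounds for applications with limited independence, \emph{SIAM J. Discrete Math.} 8 (1995), 223--250.
\bibitem{Sch} T.~Schweser, Generalized hypergraph coloring, \emph{Discuss. Math. Graph Theory} 41 (2021), 103--121.
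\bibitem{SS} T.~Schweser and M.~Stiebitz, Partitions of hypergraphs under variable degeneracy constraints, arXiv preprint (2018).
\bibitem{Wood} D.~R.~Wood, Defective and clustered graph colouring, \emph{Electron. J. Combin.}, Dynamic Survey DS23 (2018).
\end{thebibliography}

\end{document}
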